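\documentclass{amsart}

\usepackage{amsmath,amssymb}

\title[Non-uniqueness of codimension two contact embeddings]
{Infinitely many codimension two contact embeddings in every null-homologous formal class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Integer}{\mathbb{Z}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\Int}{\operatorname{Int}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We prove that, in a closed contact manifold of dimension at least $5$, every null-homologous formal class of codimension $2$ contact embeddings contains infinitely many contact isotopy classes.
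Hence a closed contact $3$-manifold with vanishing first Chern class has infinitely many formally isotopic but pairwise non-isotopic embeddings in a $5$-dimensional Darboux chart.
The embeddings are distinguished by the largest degree of a tight cyclic covering of the complement.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the uniqueness of codimension $2$ contact embeddings.
All contact structures are cooriented, and $(M^{2n-1},\xi)$ and $(N^{2n+1},\eta)$ are closed connected contact manifolds with $n\geq 2$.
Kasuya \cite{Ka} showed that if $H^2(N;\Integer)=0$, then a contact embedding $M\to N$ can exist only when $c_1(\xi)=0$.
He asked whether this condition suffices for embedding a contact $3$-manifold in the standard contact space $(\Real^5,\eta_0)$.
The existence problem has since been reduced to homotopy theory.
Casals, Pancholi and Presas \cite{CPP} proved that every formal contact embedding is formally isotopic to a genuine one; see also \cite{HH}, \cite{PP}.
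It remains to ask how many contact isotopy classes a formal class contains.
We show that there are infinitely many whenever the homology class vanishes.

\begin{theorem}\label{infinite}
Let $f\colon (M,\xi)\to (N,\eta)$ be a formal contact embedding with $f_{\ast}[M]=0$ in $H_{2n-1}(N;\Integer)$.
Then $f$ is formally isotopic to infinitely many contact embeddings such that no contactomorphism of $(N,\eta)$ takes the image of one to the image of another.
If $H_1(N;\Integer)=0$, their complements are pairwise non-contactomorphic.
\end{theorem}

There is no assumption on $\xi$ or $\eta$, and either may be overtwisted.
The homological condition is automatic if $H^2(N;\Integer)=0$.
In particular, the theorem applies to every formal class in the standard sphere $(S^{2n+1},\eta_{std})$.
For example, the standard $S^3$ has infinitely many formally standard contact embeddings in the standard $S^5$.
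By contrast, a transverse unknot in the standard $S^3$ is determined by its formal class \cite{El}.

Several cases of non-uniqueness were known.
Casals and Etnyre \cite{CaEt} found two formally isotopic but non-isotopic embeddings of the unit cotangent bundle $ST^{\ast}S^n$ in $(S^{2n+1},\eta_{std})$, and conjectured that there are infinitely many \cite[Conjecture 1.5]{CaEt}.
Zhou \cite{Zh} proved this when the ambient dimension is at least $7$.
Theorem~\ref{infinite} includes the remaining case of dimension $5$.
Further pairs were found by C\^ot\'e and Fauteux-Chapleau \cite{CF}, and by Avdek \cite{Av}, whose results cover bindings of open books and the standard unknot in a tight manifold.
In the other direction, formally isotopic embeddings with overtwisted complements are contact isotopic \cite{CP}.

As in \cite{CaEt}, we distinguish embeddings by cyclic coverings.
The main step is to show that, within one formal class, the branched covering can be placed above any prescribed contact structure by a Weinstein cobordism.

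\begin{theorem}\label{covering}
Let $f\colon (M,\xi)\to (N,\eta)$ be a null-homologous contact embedding, and let $(\Sigma,\tilde\eta)$ be a $k$-fold cyclic branched covering along $f(M)$, where $k\geq 3$.
Let $\zeta$ be any contact structure on $\Sigma$ which is homotopic to $\tilde\eta$ as an almost contact structure.
Then $f$ is formally isotopic to a contact embedding $g$ with the following properties.
\begin{enumerate}
\item There is a Weinstein cobordism from $(\Sigma,\zeta)$ to a $k$-fold cyclic branched covering of $(N,\eta)$ along $g(M)$.
\item Every cyclic covering of $N\setminus g(M)$ of sufficiently large degree is overtwisted.
\end{enumerate}
\end{theorem}

Property (2) comes from the observation of Niederkr\"uger and Presas \cite{NP} that branched coverings enlarge tubular neighborhoods, in the form given to it in \cite{CMP}.
As in \cite{PP}, we place $(M,\xi)$ in a neighborhood of an overtwisted copy of $M$.
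For property (1) we use Lazarev's idea \cite{La} of attaching several systems of handles to one overtwisted manifold; here the systems are permuted by the deck group.
The key new point is Lemma~\ref{loose}: any Legendrian sphere in the covering can be moved so that its projection is loose.
Thus a surgery which changes the covering can be made to leave $(N,\eta)$ unchanged.
The method needs cyclic coverings, and we do not treat the case $f_{\ast}[M]\neq 0$.

\section{Preliminary}

\subsection{Formal contact embeddings}
An almost contact structure on an oriented manifold $Y^{2m+1}$ is a cooriented hyperplane field with a conformal symplectic structure.
It is given by a $1$-form $\alpha$ and a $2$-form $\omega$ with $\alpha\wedge\omega^m>0$.
We denote the space of these structures by $\AC(Y)$.
Homotopies of contact structures are taken in $\AC(Y)$ unless we say otherwise.
The words ``rel $A$'' mean ``constant on a neighborhood of $A$''.

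\begin{definition}
A formal contact embedding $(M,\xi)\to(N,\eta)$ is an embedding $f$ with a homotopy of bundle monomorphisms $F_s\colon TM\to TN$ over $f$, such that $F_0=df$ and $F_1$ pulls back the almost contact structure $\eta$ to $\xi$.
A formal isotopy is a path of formal contact embeddings.
A contact embedding is regarded as a formal one with $F_s=df$.
\end{definition}

The definition makes sense for $(\xi,\eta)\in\AC(M)\times\AC(N)$.
Families of almost contact structures can be transported by automorphisms of the tangent bundle.
Hence the projection
\begin{equation}\label{fibration}
(\xi,\eta,f,F_s)\longmapsto(\xi,\eta)\in\AC(M)\times\AC(N)
\end{equation}
is a Serre fibration, and homotopies can be lifted with $f$ fixed.

\begin{theorem}[Theorem 2 of \cite{CPP}]\label{existence}
A codimension $2$ formal contact embedding of a closed contact manifold in a contact manifold of dimension at least $5$ is formally isotopic to a contact embedding.
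\end{theorem}

The target need not be closed.

\subsection{Cyclic coverings}\label{cyclic}
Let $K\subset N$ be a closed connected oriented null-homologous submanifold of codimension $2$.
A \emph{cyclic covering} of $N\setminus K$ of degree $k$ is the covering defined by a homomorphism $H_1(N\setminus K)\to\Integer_k$ which sends the meridian to a generator.

The complex line bundle dual to $K$ is trivial.
So there are a tubular neighborhood $K\times D^2$, with polar coordinates $(r,\theta)$ on $D^2$, and a map $\Theta\colon N\setminus K\to S^1$ equal to $\theta$ near $K$.
We call $\beta\in\AC(N)$ \emph{split} if near $K$ it is given by
$$(\alpha+r^2d\theta,\ \omega+2r\,dr\wedge d\theta)$$
for an almost contact structure $\beta|_K=(\alpha,\omega)$ on $K$.
For a path of split structures we require one common neighborhood.
If $K$ is a contact submanifold of $(N,\eta)$, we can choose the tubular neighborhood so that $\eta$ is split \cite[Theorem 2.5.15]{Ge}.

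The reduction of $\Theta_{\ast}$ modulo $k$ defines a cyclic covering.
We complete it to a \emph{$k$-fold cyclic branched covering} $p\colon\Sigma\to N$, using the model
$$p(x,r,\theta)=(x,r/\sqrt{k},k\theta)$$
near $K$, and we identify $p^{-1}(K)$ with $K$.
This model preserves $r^2d\theta$.
Hence the pull-back of a split structure $\beta$ extends to a split structure $\tilde\beta$ on $\Sigma$, which is contact if $\beta$ is.

\subsection{Overtwisted contact structures}
We use overtwistedness in the sense of \cite{BEM}, and tight means not overtwisted.
Let $\xi_{ot}$ be the overtwisted structure on an odd dimensional sphere which is homotopic to the standard one.
Connected sum with $\xi_{ot}$ changes a contact structure by a homotopy supported in a ball.

\begin{theorem}[Theorem 1.2 of \cite{BEM}]\label{BEM}
Let $A$ be a closed subset of a closed manifold $Y$ with $Y\setminus A$ connected.
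If two contact structures are overtwisted on $Y\setminus A$ and homotopic rel $A$, then they are isotopic rel $A$.
\end{theorem}

\begin{theorem}[Casals-Murphy-Presas \cite{CMP}]\label{large}
If $(U,\ker\alpha)$ is overtwisted, then $(U\times D^2_R,\ker(\alpha+r^2d\theta))$ is overtwisted when the radius $R$ is sufficiently large.
\end{theorem}

\begin{lemma}\label{collar}
The contact structure $\xi\#\xi_{ot}$ on $M$ has a contact form $\alpha_0$ and a compact connected domain $U$ with nonempty boundary which satisfy the following.
For any $0\leq a<b$ there is an integer $l_0$ such that, if $K\subset(N,\eta)$ has a smooth tubular neighborhood $M\times D^2$ with
$$\eta=\ker(\alpha_0+r^2d\theta)\quad\text{on}\quad U\times\{a<r<b\},$$
then every cyclic covering of $N\setminus K$ of degree $l\geq l_0$ is overtwisted.
\end{lemma}
\begin{proof}
In $(S^{2n-1},\xi_{ot})$, take a standard neighborhood $S^1\times D^{2n-2}$ of a transverse circle which misses an overtwisted disk.
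Choose a contact form whose Reeb field on this neighborhood is the rotation of $S^1$.
Let $U$ be the complement of a thinner open solid torus.
Form the connected sum with $M$ inside that solid torus, and extend the form on $U$ to a contact form $\alpha_0$.
Then $U$ lies in a ball of $M$, its interior is overtwisted, and it is invariant under the Reeb flow $\varphi_t$ of $\alpha_0$.

Since $U$ lies in a ball, a cyclic covering of degree $l$ contains $U\times A_l$, where $A_l$ is the connected $l$-fold covering of the annulus $\{a<r<b\}$.
Take $R$ as in Theorem~\ref{large}.
The area of $A_l$ is proportional to $l$, so for large $l$ there is an area preserving embedding $e\colon D^2_R\to A_l$.
Write $e^{\ast}(r^2d\theta)=r^2d\theta+dh$.
Then $(x,w)\mapsto(\varphi_{-h(w)}(x),e(w))$ is a contact embedding of $U\times D^2_R$ in $U\times A_l$.
\end{proof}

\subsection{Loose Legendrians and flexible cobordisms}
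Let $\gamma_0$ be the standard stabilized Legendrian arc in a cube $C_0\subset\Real^3$; its front is a zigzag.
A \emph{loose chart} for a Legendrian $\Lambda^n$ is a contact embedding of
$$C_0\times\{(x,y)\in T^{\ast}\Real^{n-1}\mid |x|,|y|\leq\rho\},$$
with $\rho$ large, under which the preimage of $\Lambda$ is $\gamma_0\times\{y=0\}$.
A connected Legendrian with such a chart is \emph{loose}.
We use three known facts.
\begin{itemize}
\item Every Legendrian sphere is formally Legendrian isotopic to a loose one, and formally isotopic loose spheres are Legendrian isotopic \cite{Mu}.
\item A Legendrian sphere with overtwisted complement is loose; see \cite{BEM}.
\item Contact $(+1)$-surgery on a loose sphere gives an overtwisted manifold \cite{CMP}.
\end{itemize}

Cobordisms go from the negative boundary to the positive boundary.
We write $Y(\Lambda)$ for the result of Legendrian surgery on a link of spheres $\Lambda\subset Y$.
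A Weinstein cobordism made of subcritical handles, followed by one critical handle attached along a loose sphere, is flexible.

\begin{theorem}[Chapter 14 of \cite{CE}]\label{flexible}
Suppose that two flexible Weinstein structures on a cobordism $W$ of dimension at least $6$ agree near $\partial_-W$, and that their symplectic forms are homotopic rel $\partial_-W$ through nondegenerate $2$-forms.
Then they are homotopic rel $\partial_-W$ through Weinstein structures.
\end{theorem}

Let $(Q,\chi)$ be the boundary of the subcritical Weinstein domain $D^{\ast}S^n\times D^2$, and let $S_0\subset Q$ be the Legendrian zero section of $D^{\ast}S^n\times\{1\}$.
Connected sum with $(Q,\chi)$ is the result of attaching one $n$-handle in a Darboux ball, and $S_0$ runs once over this handle.
Put $\chi_{ot}=\chi\#\xi_{ot}$.
The next lemma is a form of the Weinstein concordance from $\xi_{ot}$ to the standard sphere found in \cite{CMP}.

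\begin{lemma}\label{Q}
There is a Legendrian sphere $\Lambda_0\subset(Q,\chi_{ot})$, homotopic to $S_0$, on which Legendrian surgery gives $(S^{2n+1},\eta_{std})$.
\end{lemma}
\begin{proof}
Legendrian surgery on $S_0\subset(Q,\chi)$ gives the standard sphere.
Let $S_1$ be the belt sphere, and let $S_1'$ be a loose sphere formally isotopic to $S_1$.
Contact $(+1)$-surgery on $S_1'$ gives an overtwisted manifold $(Q',\chi')$.
It contains a dual sphere $S_0'$ on which Legendrian surgery gives back the standard sphere.

Take the connected sum with $\xi_{ot}$ at a point missed by the formal isotopy.
Then $S_1$ and $S_1'$ are both loose, hence Legendrian isotopic.
So $(Q',\chi'\#\xi_{ot},S_0')$ is contactomorphic to $(Q,\chi_{ot},S_0)$.
By Theorem~\ref{BEM}, $\chi'$ is isotopic to $\chi'\#\xi_{ot}$.
Let $\Lambda_0$ be the image of $S_0'$ under this isotopy followed by the contactomorphism.
\end{proof}

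\section{Proof of Theorem~\ref{infinite}}

In this section we assume Theorem~\ref{covering}.
We first construct the contact structures $\zeta$ to which it will be applied.

\subsection{Contact structures which stay tight under surgery}\label{staytight}

\begin{prop}\label{tight}
Every contact structure on a closed connected manifold $Y^{2n+1}$, $n\geq2$, is homotopic to a contact structure $\zeta$ such that every Weinstein cobordism from $(Y,\zeta)$ has tight positive boundary.
\end{prop}

We follow the strategy of \cite{BGMZ} of transporting nonzero contact homology along a Weinstein cobordism.
The starting manifold is an iterated version of the spinal open books of \cite{LVW}.

\begin{lemma}\label{hypertight}
For every closed contact manifold $Y^{2m+1}$, $m\geq0$, there is a Liouville cobordism $(W,\lambda)$ from $Y$ to a manifold $Y'$ such that
\begin{enumerate}
\item[(a)] there is a retraction $q\colon W\to Y$ with $TW\cong q^{\ast}(TW|_Y)$ as complex bundles;
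\item[(b)] every closed Reeb orbit of $\lambda|_{Y'}$ is nonzero in $H_1(W,Y;\Real)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may treat the components of $Y$ separately.
Let $(S,\sigma)$ be the Liouville annulus obtained from the standard disk $D$ by attaching a collar and a $1$-handle.
Put $P=S\setminus\Int D$, and choose a smooth retraction $\vartheta\colon P\to\partial D$.
For $m=0$ we take $W=P$.

Let $m\geq1$.
By Giroux's theorem \cite{Gi} (see also \cite{HH}), $Y$ is the contact open book of a Liouville domain $F$ and an exact symplectomorphism $\phi$ which is the identity near $B=\partial F$.
Let $W_B$ be a cobordism from $B$ to $B'$ given by induction.
After rescaling and inserting a collar, $F'=F\cup W_B$ is a Liouville domain with a form $\lambda'$.
Extend $\phi$ by the identity.
The mapping torus $F'_{\phi}\to\partial D$ carries a $1$-form $\lambda_{\phi}$ which is a Liouville form on each fiber and equals $\lambda'$ near $W_B\times\partial D$.
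Set
$$W=\vartheta^{\ast}F'_{\phi}\cup(W_B\times D),\qquad \lambda=\lambda_{\phi}+c\sigma .$$
Here $\lambda_{\phi}$ is extended by $\lambda'$ on $W_B\times D$, and $\sigma$ is pulled back by the projection $W\to S$.

For large $c$ the form $d\lambda$ is symplectic.
On $W_B\times S$ its Liouville field is the sum of the Liouville fields of the factors.
Over $P$ it projects to the Liouville field of $\sigma$ up to an error $O(1/c)$.
Thus it points inward along $F_{\phi}\cup(B\times D)$ and outward along $W|_{\partial S}\cup(B'\times S)$.
We round the corners, all of which lie in the product region.
Then $W$ is a Liouville cobordism whose negative boundary is the contact open book of $(F,\phi)$, that is, $Y$.

The retraction $W_B\to B$ gives a fiberwise retraction of $W$ to $\vartheta^{\ast}F_{\phi}\cup(B\times D)$, and $\vartheta$ retracts this space to $Y$.
Let $q$ be the composition.
The isomorphism in (a) for $W_B$ can be normalized to be the identity over $B$.
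It then shows that the tangent bundle along the fibers of $W\to S$ is pulled back by $q$.
Since $TS$ is trivial, (a) follows.

On $B'\times S$ the Reeb field is that of $B'$.
On $W|_{\partial S}$ it is transverse to the fibers.
On the rounded corners it is a nonnegative combination of the Reeb field of $B'$ and the rotation along $\partial S$, with coefficients constant on each orbit.
So a closed orbit either winds nontrivially around $S$, or is a closed Reeb orbit in a copy of $B'$.
In the first case it is detected by the map $(W,Y)\to(S,D)$.
In the second case it is detected by the map $W\to F'/F=W_B/B$, which collapses $Y$ to a point.
This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tight}]
Take $W$ and $Y'$ from Lemma~\ref{hypertight}.
We first construct a Weinstein cobordism in the opposite direction, by the surgery method of \cite[Section 2]{BCS}.
By (a), the reverse of $W$ is a stably complex bordism from $Y'$ to $Y$ whose stable complex tangent bundle is pulled back by $q$.
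Surgery below the middle dimension in the interior makes $q$ an $(n+1)$-connected map.
As $q$ is still a retraction, the pair $(W,Y)$ is then $n$-connected.
By Wall's theorem on geometric connectivity, $W$ is obtained from $Y'$ by attaching handles of index at most $n+1$.
In this range of indices the stable complex structure comes from an almost complex structure extending the one given along $Y'$.
Eliashberg's existence theorem \cite[Theorem 13.1]{CE} now makes $W$ a Weinstein cobordism from the contact manifold $Y'$ to some $(Y,\zeta)$.

The structure $\zeta$ is stably homotopic to the given one.
So the two differ by connected sum with a stably trivial almost contact structure on $S^{2n+1}$, which has a Stein fillable representative by \cite[Theorem 1.2]{BCS}.
After a boundary connected sum of $W$ with this filling, $\zeta$ is in the given homotopy class.

Suppose that a Weinstein cobordism from $(Y,\zeta)$ has overtwisted positive boundary.
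The contact homology of that boundary vanishes \cite{BvK}, \cite{CMP}.
Liouville cobordisms induce unital maps \cite{Pa}, so $1=0$ in the contact homology of $Y'$.
Let $\alpha'$ be the contact form in (b), and fix a nondegenerate form $\alpha_1>\alpha'$.
The unit already vanishes in the contact homology of $\alpha_1$ below some action $a$.
By the filtered cobordism maps, the same holds for every nondegenerate form $\alpha<\alpha_1$.
Hence each such $\alpha$ has a contractible Reeb orbit of period less than $a$.
Letting $\alpha$ converge to $\alpha'$, we obtain a contractible Reeb orbit of $\alpha'$.
This contradicts (b).
\end{proof}

\subsection{Proof of Theorem~\ref{infinite}}
\begin{proof}
For a null-homologous contact embedding $g$, let $d(g)$ be the supremum of the degrees of the tight cyclic coverings of $N\setminus g(M)$, with $d(g)=0$ if there is none.
It depends only on the contactomorphism type of the pair $(N,g(M))$.
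If $H_1(N;\Integer)=0$, the meridian generates $H_1(N\setminus g(M))$, and $d(g)$ depends only on the complement.

By Theorem~\ref{existence} we may assume that $f$ is a contact embedding.
For $k\geq3$, let $(\Sigma,\tilde\eta)$ be a $k$-fold cyclic branched covering along $f(M)$.
Choose $\zeta$ homotopic to $\tilde\eta$ by Proposition~\ref{tight}, and let $g_k$ be given by Theorem~\ref{covering}.
By (1), a $k$-fold cyclic branched covering along $g_k(M)$ is tight, and so is the complement of its branch locus.
Together with (2), this gives
$$k\leq d(g_k)<\infty .$$
Therefore $d$ takes infinitely many values on the formal class of $f$.
\end{proof}

\begin{remark}
If $\tilde\eta$ is homotopic to a Weinstein fillable structure, we can take that structure as $\zeta$, and Section~\ref{staytight} is not needed.
This is the case for the standard embedding $S^{2n-1}\subset S^{2n+1}$.
\end{remark}

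\begin{corollary}
Every formal contact embedding of $(M,\xi)$ in $(\Real^{2n+1},\eta_0)$ is formally isotopic to infinitely many pairwise non-isotopic contact embeddings.
In particular, a closed connected contact $3$-manifold with $c_1(\xi)=0$ has infinitely many formally isotopic but non-isotopic contact embeddings in $(\Real^5,\eta_0)$.
\end{corollary}
\begin{proof}
Regard $(\Real^{2n+1},\eta_0)$ as the complement of a point in the standard sphere, and apply Theorem~\ref{infinite}.
The embeddings and the formal isotopies between them can be moved off this point, since $2n<2n+1$.
An isotopy of contact embeddings extends to a contact isotopy of the sphere \cite{Ge}, so the embeddings remain distinct.
For the last assertion, a formal contact embedding exists by \cite[Theorem 1.2]{Ka}, because contact structures on $\Real^5$ inducing the same orientation are homotopic.
\end{proof}

\begin{corollary}
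Let $\xi=\ker\alpha$ be overtwisted and let $\varepsilon>0$.
Every null-homologous formal class contains a contact embedding $M\to N$ which does not extend to a contact embedding of $(M\times D^2_{\varepsilon},\ker(\alpha+r^2d\theta))$.
\end{corollary}
\begin{proof}
By Theorem~\ref{BEM} we may identify $\xi$ with $\xi\#\xi_{ot}$.
After decreasing $\varepsilon$, we may replace $\alpha$ by the form $\alpha_0$ of Lemma~\ref{collar}.
That lemma bounds $d(g)$ uniformly for all $g$ which extend.
On the other hand, $d$ is unbounded on the formal class.
\end{proof}

\begin{remark}
It is stated in \cite{Av} that in ambient dimension at least $7$ an overtwisted contact submanifold is stabilized in the sense of that paper.
We do not use this notion.
The proof above shows that such a submanifold can have a tight branched covering of any prescribed degree $k\geq3$, so in this respect it does not behave like a stabilized transverse knot.
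\end{remark}

\section{Proof of Theorem~\ref{covering}}

We identify $M$ with $K=f(M)$.
We fix a tubular neighborhood in which $\eta$ is split, and the covering $p\colon\Sigma\to N$, as in Section~\ref{cyclic}.
We shall keep $K$ fixed and deform the contact structure of $N$.

\subsection{Deformations of the ambient structure}

\begin{definition}
A path of split almost contact structures on $N$ is \emph{admissible} if it is homotopic in $\AC(N)$, with fixed endpoints, to a path of contact structures.
\end{definition}

\begin{lemma}\label{formal}
Let $\beta_t$ be an admissible path from $\eta$ to $\eta'$ such that $\beta_t|_K$ is a contractible loop in $\AC(K)$.
Then there is a contactomorphism $\psi\colon(N,\eta')\to(N,\eta)$ such that $\psi|_K$ is formally isotopic to the inclusion $\iota\colon(K,\xi)\to(N,\eta)$.
\end{lemma}
\begin{proof}
Apply Gray's theorem to the reverse of the path of contact structures.
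We get an isotopy $\psi_t$ with $(\psi_1)_{\ast}\eta'=\eta$.
The path $(\beta_t|_K,\beta_t,\iota)$, followed by $(\xi,(\psi_t)_{\ast}\eta',\psi_t\circ\iota)$, lies in the total space of the fibration \eqref{fibration}.
It projects to a contractible loop.
Hence its endpoints lie in the same path component of the fiber, and we take $\psi=\psi_1$.
\end{proof}

The next lemma restates Theorem~\ref{existence}.
In it, $Y$ is either $N$ or $\Sigma$.

\begin{lemma}\label{adjust}
Let $Z\subset Y$ be a closed set disjoint from $K$, and let $\beta_t$ be a path in $\AC(Y)$ rel $Z$.
Suppose that $\beta_0$ is contact, and that $\beta_1$ is split and is contact near $K$.
Then $\beta_t$ is homotopic, with fixed endpoints, to a path of contact structures rel $Z$ from $\beta_0$ to some $\beta'$, followed by a path from $\beta'$ to $\beta_1$ rel $K\cup Z$.
\end{lemma}
\begin{proof}
The inclusion $\iota$ is a contact embedding of $(K,\beta_1|_K)$ in $(Y,\beta_1)$.
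By \eqref{fibration}, it becomes a formal contact embedding in $(Y,\beta_t)$, continuously in $t$.
Apply Theorem~\ref{existence} at $t=0$ with target $Y\setminus Z$, and extend the resulting isotopy of $K$ to an isotopy $\psi_t$ of $Y$ rel $Z$.
Let $\delta_t$ be the path which goes from $\psi_1^{\ast}\beta_0$ back to $\beta_0$ and then to $\beta_1$.
Along this path $\iota$ carries formal data $F_{s,t}$, which equal $d\iota$ when $s=0$ or $t\in\{0,1\}$.
Write $F_{s,t}=G_{s,t}\circ d\iota$, where the $G_{s,t}$ are automorphisms of $TY$, supported near $K$ and equal to the identity when $s=0$ or $t\in\{0,1\}$.
Then $G_{s,t}^{\ast}\delta_t$ deforms $\delta_t$ to a path all of whose members induce $\beta_1|_K$ on $K$.

By the neighborhood theorem \cite[Theorem 2.5.15]{Ge}, a further isotopy, supported near $K$ and fixing $K$ pointwise, takes $\psi_1^{\ast}\beta_0$ to a structure $\beta'$ equal to $\beta_1$ near $K$.
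At a point of $K$, an almost contact structure inducing $\beta_1|_K$ is determined by a complement to $TK$ in $TY$ and a positive area form on this plane.
These choices form a contractible space.
So the path from $\beta'$ to $\beta_1$ can be made constant near $K$.
\end{proof}

\begin{corollary}\label{change}
Let $\beta_0$ be a split contact structure on $N$, and let $T$ be a closed tubular neighborhood of $K$.
Let $\xi_t$ be a path in $\AC(K)$ from $\beta_0|_K$ to a contact structure $\ker\alpha$.
Then there is an admissible path rel $N\setminus\Int T$ from $\beta_0$ to a contact structure equal to $\ker(\alpha+r^2d\theta)$ near $K$.
Its restriction to $K$ is $\xi_t$ followed by a constant path.
\end{corollary}
\begin{proof}
Extend $\xi_t$ to a path $\beta_t$ of split structures supported in $\Int T$, by cutting off the parameter $t$ with a function of $r$.
Follow $\beta_t$ by the reverse of the second path in Lemma~\ref{adjust}.
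\end{proof}

\subsection{Legendrian spheres with loose projection}
In this subsection and the next, $\eta$ is any split contact structure.
We put $A=K\cup V$, where $V\subset N\setminus K$ is a compact connected hypersurface with nonempty boundary, and $\tilde A=p^{-1}(A)$.
Both $N\setminus A$ and $\Sigma\setminus\tilde A$ are connected.

\begin{lemma}\label{loose}
Let $k\geq3$.
Let $\Lambda\subset\Sigma\setminus\tilde A$ and $\Lambda'\subset N\setminus A$ be Legendrian spheres, and let $O\subset N$ be a neighborhood of a point of $K$.
After a Legendrian isotopy of $\Lambda$ in $\Sigma\setminus\tilde A$, the map $p$ embeds $\Lambda$ in $N\setminus\Lambda'$, and $p(\Lambda)$ has a loose chart in $O$.
\end{lemma}

The loose chart is allowed to meet $K$.

\begin{proof}
\emph{Step 1: a curve in dimension $3$.}
Consider $\Real^3$ with coordinates $z$ and $w=u+iv=re^{i\theta}$, and with the form
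$$dz+r^2d\theta=d\hat z-2v\,du,\qquad \hat z=z+uv .$$
A decreasing diffeomorphism $h$ from an open interval onto $\Real$ defines a properly embedded Legendrian curve
$$\gamma_h=\{z=h(\theta),\ r^2=-h'(\theta)\}.$$
The map $(z,r,\theta)\mapsto(z,r/\sqrt k,k\theta)$ sends the Legendrian line $\{v=1,\ z=u\}$ to the curve $\gamma=\gamma_{h_1}$, where $h_1(\theta)=\cot(\theta/k)$ on $(0,k\pi)$.
We claim that $(\Real^3,\gamma)$ contains a copy of the pair $(C_0,\gamma_0)$.

Compare $\gamma$ with the curve
$$\Gamma\colon\quad u=t^3-3t,\quad v=t^2-1,\quad z=\tfrac15t^5+3t\qquad(t\in\Real).$$
Along $\Gamma$ we have $r^2\dot\theta=-(t^4+3)=-\dot z$, and $\theta$ decreases from $3\pi$ to $0$.
So $\Gamma=\gamma_{h_0}$ for a function $h_0$ on $(0,3\pi)$.
Its front $(u,\hat z)$ satisfies $du/dt=3(t^2-1)$ and $d\hat z/dt=6(t^2-1)^2$, and is therefore an embedded zigzag.
Thus $\Gamma$ is a stabilized line, and $(\Real^3,\Gamma)$ contains a copy of $(C_0,\gamma_0)$ inside some slab $\{|z|<R\}$.

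Since $k\geq3$, there is a decreasing diffeomorphism $h\colon(0,k\pi)\to\Real$ which equals $h_0$ on $h_0^{-1}([-R,R])$ and equals $h_1$ near the ends.
Then $\gamma_h$ coincides with $\Gamma$ in the slab.
The convex combinations of $h$ and $h_1$ give a compactly supported Legendrian isotopy from $\gamma_h$ to $\gamma$.
Extending it to a contact isotopy proves the claim.

Let $j\colon C_0\to\Real^3$ be the contact embedding just found, and let $\kappa>0$ be its conformal factor.
Then $(e,x,y)\mapsto(j(e),x,\kappa(e)y)$ is a contact embedding of $C_0\times T^{\ast}\Real^{n-1}$ in $\Real^3\times T^{\ast}\Real^{n-1}$.
Hence $\gamma\times\{y=0\}$ has a compact loose chart.

\emph{Step 2: moving $\Lambda$ close to $K$.}
Take Darboux coordinates $(z,x,y)$ on $K$ at the given point.
They give a chart of $\Sigma$ over $O\setminus(V\cup\Lambda')$, in which $K=\{w=0\}$ and the contact form is
$$d\hat z-y\,dx-2v\,du .$$
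The contact dilations $(z,x,y,w)\mapsto(c^2z,cx,cy,cw)$ commute with $p$.
So we may assume that the chart contains the segment
$$I=\{x=y=0,\ u=z=0,\ 0\leq v\leq1\}.$$
A function $H(x,u)$ defines the Legendrian $\Lambda_H=\{\hat z=H,\ y=H_x,\ 2v=H_u\}$.
Compactly supported contact isotopies of the connected manifold $\Sigma\setminus\tilde A$ act transitively on germs of Legendrians at points.
Hence we can move $\Lambda$ so that it agrees with $\Lambda_{2u}$ near the endpoint $v=1$ of $I$.
By general position, it has no other point on $I$.
Then $\Lambda$ agrees with $\Lambda_{2u}$ in a neighborhood $O'$ of $I$.

Take a small $\varepsilon>0$ and a function $0\leq b(x)\leq1$, supported in $\{|x|\leq\varepsilon\}$ and equal to $1$ near $0$.
Take a function $\mu(u)$, supported in $[-\varepsilon,\varepsilon]$, such that $\mu(u)=u$ near $0$, $-\varepsilon\leq\mu'\leq1$, and $|\mu|(1+\max|db|)\leq\varepsilon$.
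For $0<\delta\leq1$ put
$$H_{\delta}=2u-2(1-\delta)b(x)\mu(u).$$
On $\Lambda_{H_{\delta}}$ we have $\delta\leq v\leq1+\varepsilon$, and the part which depends on $\delta$ stays within distance $O(\varepsilon)$ of $I$.
So we obtain a Legendrian isotopy $\Lambda_{\delta}$ of $\Lambda=\Lambda_1$, supported in $O'$ and disjoint from $\tilde A$.
There is a box $G=\{|x|,|y|,|z|,|w|<c\}$, independent of $\delta$, such that
$$\Lambda_{\delta}\cap G=\{y=0,\ v=\delta,\ z=\delta u\}\cap G .$$

\emph{Step 3: the projection.}
We have $p^{-1}(p(G))=G$.
The dilation by $1/\delta$ takes $p(G)$ to a box, and takes $p(\Lambda_{\delta})\cap p(G)$ to the part of $\gamma\times\{y=0\}$ in that box.
These boxes exhaust $\Real^{2n+1}$ as $\delta\to0$.
By Step 1, for small $\delta$ the immersed Legendrian $p(\Lambda_{\delta})$ has a loose chart in $p(G)$, where it is embedded.
A generic small Legendrian perturbation away from this chart removes its double points and its intersections with $\Lambda'$.
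The perturbation lifts to a Legendrian isotopy of $\Lambda_{\delta}$.
\end{proof}

\subsection{Surgery in the complement of $K$}

\begin{prop}\label{surgery}
Let $k\geq3$, and let $\zeta$ be a contact structure on $\Sigma$ which is homotopic to $\tilde\eta$ rel $\tilde A$.
Then there are an admissible path rel $A$ from $\eta$ to a contact structure $\eta'$, and a Weinstein cobordism from $(\Sigma,\zeta)$ to $(\Sigma,\tilde\eta')$.
\end{prop}
\begin{proof}
\emph{Step 1: the surgery link.}
Choose disjoint Darboux balls $B,B'\subset N\setminus A$ over which the homotopy from $\zeta$ to $\tilde\eta$ is constant.
Take connected sums inside $B$ and $B'$, respectively, to form
$$(N^{\ast},\eta^{\ast})=(N,\eta)\#(Q,\chi)\#(Q,\chi_{ot}).$$
Let $\Lambda'$ be the copy of $\Lambda_0$ in the last summand.
By Lemma~\ref{Q}, $N^{\ast}(\Lambda')$ is contactomorphic to $(N,\eta)\#(Q,\chi)$ by a map which is the identity outside $B'$.

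The branched covering $(\Sigma^{\ast},\tilde\eta^{\ast})$ of $N^{\ast}$ is the connected sum of $\Sigma$ with $2k$ copies of $Q$.
On the same manifold we define a second contact structure
$$\zeta^{\ast}=\zeta\#\chi_{ot}\#(2k-1)\chi ,$$
where $\chi_{ot}$ is placed on one of the summands lying over $B$.
The structures $\zeta^{\ast}$ and $\tilde\eta^{\ast}$ are homotopic rel $\tilde A$, and both are overtwisted outside $\tilde A$.
By Theorem~\ref{BEM}, an isotopy rel $\tilde A$ takes $\zeta^{\ast}$ to $\tilde\eta^{\ast}$.
It carries the copy of $\Lambda_0$ in the overtwisted summand of $\zeta^{\ast}$ to a Legendrian sphere $\Lambda$ in $(\Sigma^{\ast}\setminus\tilde A,\tilde\eta^{\ast})$, and
\begin{equation}\label{upstairs}
\Sigma^{\ast}(\Lambda)\cong(\Sigma,\zeta)\#(2k-1)(Q,\chi).
\end{equation}
Moreover $p|_{\Lambda}$ is homotopic in $N^{\ast}\setminus A$ to the sphere $S_0$ of the summand at $B$.

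Apply Lemma~\ref{loose} to $N^{\ast}$.
It preserves both properties, and makes $L=p(\Lambda)$ an embedded sphere disjoint from $\Lambda'$, with a loose chart away from the two summands.
Put
$$N'=N^{\ast}(\Lambda'\cup L).$$
The surgeries do not affect a neighborhood of $A$.

\emph{Step 2: the covering of $N'$.}
The spheres $L$ and $\Lambda'$ are simply connected, so each lifts to $k$ disjoint spheres.
The $k$-fold branched covering $\Sigma'$ of $N'$ is the result of Legendrian surgery on all these lifts.
One of them is $\Lambda$, and we may do that surgery first.
By \eqref{upstairs}, $\Sigma'$ is obtained from $(\Sigma,\zeta)$ by attaching $2k-1$ subcritical handles and then $2k-1$ critical handles.
Thus there is a Weinstein cobordism from $(\Sigma,\zeta)$ to $\Sigma'$.

\emph{Step 3: the smooth type of $N'$.}
Now do the surgery on $\Lambda'$ first, and regard $L$ as a loose sphere in $(N,\eta)\#(Q,\chi)$.
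Then $N'$ is the positive boundary of a flexible Weinstein cobordism $W$ from $(N,\eta)$.
It has an $n$-handle attached in $B$ and an $(n+1)$-handle attached along $L$.
The sphere $L$ is still homotopic to $S_0$ in $(N\#Q)\setminus A$.
Indeed, this can be checked after collapsing $B'$ to a point, and then the surgery on $\Lambda'$ makes no difference.

Let $C$ be the complement in $N$ of a sufficiently thin open regular neighborhood of $A$, and let $W_C$ be the part of $W$ over $C$.
The $n$-handle is trivially attached, and the dual handles have index at least $3$.
So both ends of $W_C$ have the same fundamental group as $W_C$.
Since $L$ is homotopic to $S_0$, the differential of the handle complex over $\Integer[\pi_1C]$ is multiplication by a group element, up to sign.
Hence $W_C$ is an $s$-cobordism of dimension $2n+2\geq6$, which is a product over $\partial C$.

By the $s$-cobordism theorem we can identify $W$ with $N\times[0,1]$, keeping the product structure of the symplectization near $N\times\{0\}$ and near $A\times[0,1]$.
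This identifies $N'$ with $(N,\eta')$, where $\eta'=\eta$ near $A$.
The map $\Theta$ extends over both handles, so it also identifies $\Sigma'$ with $(\Sigma,\tilde\eta')$.

\emph{Step 4: the contact type of $N'$.}
Choose a compatible almost complex structure on $W$ which preserves the contact planes on $\partial W$ and on the slices near $A\times[0,1]$.
The complex tangencies of the slices $N\times\{t\}$ form a path $\beta_t$ in $\AC(N)$ rel $A$ from $\eta$ to $\eta'$.

Since $W$ deformation retracts to $\partial_-W$, its symplectic form is homotopic rel $\partial_-W$, through nondegenerate forms, to that of the trivial cobordism of $(N,\eta)$.
By Theorem~\ref{flexible}, the two structures are joined by a Weinstein homotopy rel $\partial_-W$.
Taking slices along this homotopy, we get a family $\beta_{s,t}$ such that
$$\beta_{0,t}=\beta_t,\qquad \beta_{s,0}=\beta_{1,t}=\eta,$$
and every $\beta_{s,1}$ is a contact structure.
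Therefore $\beta_t$ is admissible.
\end{proof}

\subsection{Proof of Theorem~\ref{covering}}
\begin{proof}
Let $\alpha_0$ and $U$ be as in Lemma~\ref{collar}, and choose a path $\xi_t$ in $\AC(K)$ from $\xi$ to $\ker\alpha_0=\xi\#\xi_{ot}$.

First we make $K$ overtwisted.
Corollary~\ref{change} gives an admissible path, covering $\xi_t$, from $\eta$ to a contact structure $\eta_1$ equal to $\ker(\alpha_0+r^2d\theta)$ near $K$.
This path lifts to $\Sigma$, so $\zeta$ is homotopic to $\tilde\eta_1$.
By Lemma~\ref{adjust} and Gray's theorem, $\zeta$ is isotopic to a contact structure $\zeta_1$ which is homotopic to $\tilde\eta_1$ rel $K$.
Choose a tube $T=\{r\leq\varepsilon\}$ so thin that this homotopy is constant near $p^{-1}(T)$ and $\eta_1=\ker(\alpha_0+r^2d\theta)$ near $T$.
Put
$$V=U\times\{r=\varepsilon\}\subset\partial T,\qquad A=K\cup V .$$

Next we restore the contact structure $\xi$ on $K$ without changing anything near $V$.
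Corollary~\ref{change} gives an admissible path rel $N\setminus\Int T$, covering the reverse of $\xi_t$, from $\eta_1$ to a contact structure $\eta_2$.
Its lift is constant near $p^{-1}(V)$.
Hence $\zeta_1$ is homotopic to $\tilde\eta_2$ rel $p^{-1}(V)$.
By Lemma~\ref{adjust}, $\zeta_1$ is isotopic to a contact structure $\zeta_2$ which is homotopic to $\tilde\eta_2$ rel $\tilde A$.

Now apply Proposition~\ref{surgery} to $\eta_2$ and $\zeta_2$.
We obtain an admissible path rel $A$ from $\eta_2$ to a contact structure $\eta_3$, and a Weinstein cobordism from $(\Sigma,\zeta)\cong(\Sigma,\zeta_2)$ to $(\Sigma,\tilde\eta_3)$.
Near $V$ we still have $\eta_3=\ker(\alpha_0+r^2d\theta)$.
By Lemma~\ref{collar}, every cyclic covering of $(N\setminus K,\eta_3)$ of sufficiently large degree is overtwisted.

The three paths together form an admissible path from $\eta$ to $\eta_3$.
Up to constant pieces, its restriction to $K$ is $\xi_t$ followed by its reverse, which is a contractible loop.
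Let $\psi\colon(N,\eta_3)\to(N,\eta)$ be the contactomorphism of Lemma~\ref{formal}.
Then $g=\psi\circ f$ is a contact embedding of $(M,\xi)$ in $(N,\eta)$ which is formally isotopic to $f$ and satisfies (1) and (2).
\end{proof}

\end{document}
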